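\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\g}[1]{\ensuremath{\mathfrak{#1}}}
\newcommand{\cal}[1]{\ensuremath{\mathcal{#1}}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[The isoperimetric problem for large volumes]{The isoperimetric problem for large volumes\\ in noncompact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to second order at infinity, the isoperimetric profile of every symmetric space of noncompact type and rank at least two. The least perimeter of a set of volume $V$ exceeds the linear Cheeger bound by a term asymptotic to $cV/(\log V)^2$, where $c$ is given by the first Dirichlet eigenvalue of a cross-section of the Weyl chamber. The method also shows that large isoperimetric regions are polyhedral on a logarithmic scale. It gives asymptotically sharp lower bounds for the mean curvature of soap bubbles and for the first eigenvalue of domains.
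\end{abstract}

\maketitle

\section{Introduction}

The \emph{isoperimetric profile} of a Riemannian manifold $M$ assigns to each $V>0$ the infimum $I(V)$ of the perimeters $P(\Omega)$ of the sets $\Omega\subset M$ of volume $V$. A set attaining the infimum is an \emph{isoperimetric region}. If $M$ is a symmetric space of noncompact type, such regions exist for all volumes, they are bounded, and their boundaries have constant mean curvature (CMC) outside a small singular set; see~\cite{Ri}.

In this paper we study the isoperimetric problem for large volumes on an arbitrary symmetric space $M=G/K$ of noncompact type and rank $r\geq 2$. Let $\g{a}^+$ be a closed Weyl chamber, $\rho$ half the sum of the positive roots counted with multiplicity, and $h=2|\rho|$. It is known that $h$ is the Cheeger constant of $M$, that is, the infimum of $I(V)/V$; see~\cite{PS}. This says little about the optimal shapes, since geodesic balls and many other sets have isoperimetric ratio tending to $h$. To tell them apart one needs the next term of $I$.

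Our first goal is to compute this term. Consider the Euclidean simplex and its face
\[
\Delta=\{H\in\g{a}^+:2\rho(H)\leq 1\},\qquad \Gamma=\{H\in\g{a}^+:2\rho(H)=1\},
\]
of dimensions $r$ and $r-1$, and let $\lambda(\Delta)$ and $\lambda(\Gamma)$ be their first Dirichlet eigenvalues. Our main result, Theorem~\ref{th:profile}, implies that
\[
I(V)=hV+\Bigl(\frac{2\lambda(\Gamma)}{h}+o(1)\Bigr)\frac{V}{(\log V)^2}\qquad\text{as } V\to\infty.
\]
For instance, the coefficient $2\lambda(\Gamma)/h$ equals $3\pi^2h/2$ for $SL_3(\R)/SO_3$. The expansion is realized by $K$-invariant sets. It is not realized by geodesic balls, for which Laplace's method gives an excess $P-hV$ of order $V/\log V$.

Our second goal is to draw geometric consequences. We prove that, on a logarithmic scale, a large isoperimetric region is modelled on the polyhedral ball $K\exp((\log V)\Delta)\cdot o$ (Theorem~\ref{th:shape}). We bound the mean curvature of a closed embedded CMC hypersurface from below in terms of the enclosed volume, provided that $M$ has no hyperbolic plane as a factor, and we show that isoperimetric regions attain this bound asymptotically (Theorem~\ref{th:cmc}). We also obtain the asymptotically sharp Faber--Krahn inequality on $M$ (Theorem~\ref{th:FK}). We do not prove that isoperimetric regions are unique or exactly $K$-invariant.

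In rank one, geodesic balls are the isoperimetric regions. This is classical for real hyperbolic spaces, and it is the main theorem of a recent preprint of Kalaj~\cite{Ka} for the other spaces. The excess $I(V)-hV$ is then $O(V^{1-c})$ for some $c>0$, so the logarithmic term is a higher rank phenomenon. In higher rank, W.-T.~Hsiang and W.-Y.~Hsiang~\cite{HH} studied products of real space forms, where reflections are available. W.-Y.~Hsiang~\cite{Hs} considered general noncompact symmetric spaces, bounded the mean curvature of closed CMC hypersurfaces from below by a constant, and investigated $K$-invariant examples. John~\cite{Jo} proposed a substitute for Steiner symmetrization. To our knowledge, the second term of the profile had not been determined for any irreducible space of rank at least two.

We use no symmetrization. As in the canonical extension method of Dom\'inguez-V\'azquez~\cite{DV}, we pass from $M$ to a section of a free polar action with minimal orbits. The relevant action is one of those used in~\cite{DS}, and its section is the flat subspace $\ker\rho$, which is parallel to $\Gamma$. The extension method deals with objects that are invariant under the group, and no set of finite positive volume is invariant. We replace invariance by a wavelet transform which records, for each simple root, up to which scale a function is almost invariant. The logarithms of these scales define a point of a maximal flat, and this point turns out to be essentially confined to $(\log V)\Delta$.

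Several ingredients come from earlier work. Iterated Littlewood--Paley decompositions on nilpotent groups appear in the theory of flag kernels~\cite{NRSW}, and the smoothing argument of Lemma~\ref{lem:smoothing} is due to Christ~\cite{Ch} and to Ricci and Stein~\cite{RS}. The Dirichlet condition on the walls of the Weyl chamber is familiar from the study of Brownian loops~\cite{ABJ}. The polyhedral balls above are balls of one of the Finsler metrics considered in~\cite{KL}.

Section~\ref{sec:transform} constructs the wavelet transform and proves the confinement property. The expansion of the profile is derived in Section~\ref{sec:profile}, and Section~\ref{sec:applications} contains the three applications.

\section{The solvable model of a noncompact symmetric space and the associated wavelet transform}\label{sec:transform}

We first fix notation; see~\cite{He} for the structure theory. In this section the rank $r\geq 1$ is arbitrary. Let $\g{g}=\g{k}\oplus\g{a}\oplus\g{n}$ be an Iwasawa decomposition, with positive restricted roots $\Sigma^+$ and simple roots $\alpha_1,\dots,\alpha_r$. The Lie algebra $\g{n}=\bigoplus_{\alpha\in\Sigma^+}\g{g}_\alpha$ is generated by $\g{g}_{\alpha_1},\dots,\g{g}_{\alpha_r}$. Let $\xi\in\g{a}$ be the unit vector with $2\rho=h\langle\xi,\cdot\rangle$. It satisfies $\alpha(\xi)>0$ for all $\alpha\in\Sigma^+$. We put $\g{b}=\ker\rho$.

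We identify $M$ with the solvable group $NA$ endowed with a left-invariant metric, so that the base point $o$ is the identity. The subspaces $\g{a}$ and $\g{g}_\alpha$ are mutually orthogonal for this metric, and we regard their elements as left-invariant vector fields. For a measurable set $E\subset M$, $n\in N$ and $H\in\g{a}$ we have
\begin{equation}\label{eq:modular}
\vol(E\, n\exp H)=e^{-2\rho(H)}\vol(E).
\end{equation}
Hence, writing $s=n\exp H$, the formulas
\[
U(s)u(x)=e^{-2\rho(H)}u(xs),\qquad \pi(s)f(x)=e^{-\rho(H)}f(xs)
\]
define isometric representations of $NA$ on $L^1(M)$ and on $L^2(M)$, respectively. Functions are real valued, and $\|\cdot\|$ without subscript is an $L^2$ norm or an operator norm. For a finite signed measure $\mu$ on $N$ we put $\pi(\mu)=\int\pi(n)\,d\mu(n)$. Note that $d\pi(Z)f=Zf-\rho(Z)f$ for $Z\in\g{a}$. Given a subspace $\g{c}\subset\g{a}$ with orthonormal basis $\{Z_k\}$, we write
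\[
E_\g{c}(f)=\sum_k\|d\pi(Z_k)f\|^2.
\]
The letters $C$, $c$ and $\theta\leq 1/2$ denote positive constants that may change from line to line. They depend only on $M$ and on data that have been declared fixed.

\begin{theorem}\label{th:transform}
There is a signed measure $\mu$ on $N$, with $\int e^{d(o,n)}d|\mu|(n)<\infty$, such that the operator $T=\pi(\mu)$ and the transform
\[
Wf(H)=T\pi(\exp(-H))f,\qquad f\in L^2(M),\ H\in\g{a},
\]
have the following properties.
\begin{enumerate}[{\rm (i)}]
\item $W$ is a linear isometry from $L^2(M)$ into $L^2(\g{a};L^2(M))$, and $W(\pi(\exp Z)f)(H)=Wf(H-Z)$ for all $Z\in\g{a}$.
\item For all $Y\in\g{n}$ and $Z\in\g{a}$,
\[
\|(\pi(\exp Y)-1)T\|+\|T(\pi(\exp Y)-1)\|\leq C|Y|^\theta,\qquad \|[\pi(\exp Z),T]\|\leq C|Z|.
\]
\item Let $L,\kappa\geq 1$. If $\|f\|\leq 1$, $\|f\|_1^2\leq e^L$ and $\|\pi(\exp Y)f-f\|\leq\kappa|Y|^{1/2}$ for all $Y\in\g{a}\cup\g{n}$, then
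\[
\|Wf(H)\|\leq C\kappa\, e^{-\theta\dist(H,L\Delta)}\qquad\text{for all }H\in\g{a}.
\]
\end{enumerate}
\end{theorem}

The proof requires two tools. The first is a local average. For $0<\tau\leq 1$, let $\cal{A}^\g{n}_\tau$ and $\cal{A}^\g{a}_\tau$ be the averages of $\pi(\exp Y)$ over the balls $|Y|\leq\tau$ of $\g{n}$ and of $\g{a}$. Both are self-adjoint contractions. Put $\cal{A}_\tau=\cal{A}^\g{n}_\tau\cal{A}^\g{a}_\tau$ and $m=\dim M$. Then $|\cal{A}_\tau u(x)|\leq C\tau^{-m}\int_{B(x,2)}|u|$ and $\|\cal{A}_\tau u\|_1\leq C\|u\|_1$, whence
\begin{equation}\label{eq:average}
\|\cal{A}_\tau u\|^2\leq C\tau^{-m}\,\|u\|_1\,\sup_{x\in M}\int_{B(x,2)}|u|.
\end{equation}

The second tool is the following version of the argument in~\cite{Ch,RS}. Schwartz functions on a connected subgroup of $N$ are defined by means of exponential coordinates, and we regard them as signed measures on $N$.

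\begin{lemma}\label{lem:smoothing}
Fix Schwartz functions $\sigma_1,\dots,\sigma_k$ on connected subgroups of $N$. Let $N'$ be the group generated by these subgroups, $\g{n}'$ its Lie algebra, and $R=\pi(\sigma_1)\cdots\pi(\sigma_k)$. Then
\[
\|(\pi(\exp Y)-1)R\|+\|R(\pi(\exp Y)-1)\|\leq C|Y|^\theta\qquad\text{for all }Y\in\g{n}'.
\]
\end{lemma}

\begin{proof}
Since $R^*$ has the same form as $R$, it suffices to estimate the first term, and we may assume $0<|Y|\leq 1$. Let $B=RR^*$. For each $l$ we have $B^l=\pi(\Phi_*\varphi)$, where $\varphi$ is a Schwartz function on a Euclidean space and $\Phi$ is the multiplication map from a product of copies of the given subgroups to $N'$. This map is polynomial in exponential coordinates. As $l$ grows, the images of these maps increase and exhaust $N'$. Fix a power of two $l$ for which the image has positive measure. By Sard's theorem, $d\Phi$ has a minor $J$ of order $\dim N'$ that is not identically zero.

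Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $0<\delta\leq 1$ put $\varphi_\delta=\chi(J/\delta)\varphi$. If $J$ has degree $d\geq 1$, we can choose linear coordinates in which it contains the monomial $x_1^d$. Then $\{|J|\leq 2\delta\}$ meets each line parallel to the first axis in a set of length at most $C\delta^{1/d}$. Thus $\|\varphi-\varphi_\delta\|_1\leq C\delta^\theta$, which also holds if $J$ is constant.

By Cramer's rule there is a polynomial vector field $\tilde Y$, depending linearly on $Y$, such that $\tilde Y/J$ is $\Phi$-related to the right-invariant vector field generated by $Y$. For $u\in C_c^\infty(N')$, integration by parts gives
\[
\Bigl|\frac{d}{dt}\int u(\exp(tY)\Phi)\,\varphi_\delta\Bigr|\leq\|u\|_\infty\,\|\dive(\varphi_\delta\tilde Y/J)\|_1\leq C\|u\|_\infty|Y|\delta^{-2}.
\]
So left translation by $\exp Y$ changes $\Phi_*\varphi$ by at most $C(\delta^\theta+|Y|\delta^{-2})$ in total variation. Taking $\delta=|Y|^{1/3}$ and writing $D=\pi(\exp Y)-1$, we get $\|DB^l\|\leq C|Y|^\theta$. The lemma now follows from the inequalities $\|DB^j\|^2=\|DB^{2j}D^*\|\leq 2\|DB^{2j}\|$ and $\|DR\|^2\leq 2\|DB\|$.
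\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transform}]
Let $N_i$ be the connected subgroup whose Lie algebra is generated by $\g{g}_{\alpha_i}$. It is a stratified group, and conjugation by $\exp H$ acts on it as the dilation of ratio $e^{\alpha_i(H)}$. Let $\cal{L}_i=-\sum_k Y_k^2$ be the sub-Laplacian given by an orthonormal basis of $\g{g}_{\alpha_i}$. It is a nonnegative self-adjoint operator on $L^2(N_i)$ with trivial kernel. Its heat kernel at time one is a symmetric probability density $p_i$ of Schwartz class~\cite[Chapter~1]{FS}. The restriction of $\pi$ to $N_i$ is a multiple of the right regular representation, so $\cal{L}_i$ also acts on $L^2(M)$. For $t\in\R$ define
\[
P_i^t=\exp(-e^{2t}\cal{L}_i),\qquad Q_i^t=\sqrt{8}\,e^{2t}\cal{L}_i\exp(-e^{2t}\cal{L}_i).
\]
Then $P_i^0=\pi(p_i)$ and $Q_i^0=\pi(q_i)$, where $q_i=\sqrt 8\,\cal{L}_ip_i$ is a Schwartz function with integral zero. The kernels of $P_i^t$ and $Q_i^t$ are the images of these measures under the dilation of ratio $e^t$. Moreover,
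\begin{equation}\label{eq:conjugation}
\pi(\exp H)\,Q_i^t\,\pi(\exp(-H))=Q_i^{t+\alpha_i(H)},
\end{equation}
and similarly for $P_i^t$. By the spectral theorem, $\|Q_i^t\|\leq C$, $\|Q_i^t-Q_i^0\|\leq C|t|$ and
\begin{equation}\label{eq:calderon}
\int_\R\|Q_i^tf\|^2\,dt=\|f\|^2.
\end{equation}

We set $\mu=c_0\,q_r*\dots*q_1$, where $c_0>0$ is chosen so that $c_0^2\,dH=d\alpha_1\cdots d\alpha_r$. Conjugating by $\exp(t\xi)$ with $t$ of order $\log(2+|Y|)$, one sees that $d(o,\exp Y)\leq C\log(2+|Y|)$ for $Y\in\g{n}$. This gives the integrability condition on $\mu$. By~\eqref{eq:conjugation},
\begin{equation}\label{eq:normW}
\|Wf(H)\|=c_0\,\bigl\|Q_r^{\alpha_r(H)}\cdots Q_1^{\alpha_1(H)}f\bigr\|.
\end{equation}
Applying~\eqref{eq:calderon} for $i=r,\dots,1$ shows that $W$ is an isometry, and the second claim of~(i) is immediate. Item~(ii) follows from Lemma~\ref{lem:smoothing}, since the $N_i$ generate $N$, and from~\eqref{eq:conjugation}.

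Now let $f$ be as in~(iii). We consider each face of $L\Delta$ in turn. Suppose first that $\alpha_j(H)=2t\leq 0$ for some $j$. The continuity assumption on $f$ gives $\|f-P_j^tf\|\leq C\kappa e^{t/2}$. By Lemma~\ref{lem:smoothing}, the operator $R=Q^0_{j-1}\cdots Q^0_1P^0_j$ satisfies $\|(\pi(\exp Y)-1)R\|\leq C|Y|^\theta$ for all $Y$ in the Lie algebra of $N_j$. Since $q_j$ has integral zero, it follows that $\|Q_j^tR\|\leq Ce^{\theta t}$. The simple roots are linearly independent, so by~\eqref{eq:conjugation} the operator $Q_j^tR$ is conjugate under $\pi(A)$ to
\[
Q_j^{2t}\,Q_{j-1}^{\alpha_{j-1}(H)}\cdots Q_1^{\alpha_1(H)}P_j^t.
\]
Inserting $f=(f-P_j^tf)+P_j^tf$ into~\eqref{eq:normW}, we obtain $\|Wf(H)\|\leq C\kappa e^{\theta\alpha_j(H)}$.

Suppose next that $s=2\rho(H)-L\geq 0$, and let $u=\pi(\exp(-H))f$. By~\eqref{eq:modular} we have $\|u\|_1=e^{-\rho(H)}\|f\|_1\leq e^{-s/2}$. Since $A$ is abelian, $\|u-\cal{A}^\g{a}_\tau u\|\leq\kappa\tau^{1/2}$, and by~(ii), $\|T-T\cal{A}^\g{n}_\tau\|\leq C\tau^\theta$. Together with~\eqref{eq:average}, this yields
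\[
\|Wf(H)\|=\|Tu\|\leq C\bigl(\kappa\tau^{1/2}+\tau^\theta+\tau^{-m/2}e^{-s/2}\bigr).
\]
The choice $\tau=e^{-s/(2m)}$ gives $\|Wf(H)\|\leq C\kappa e^{-\theta s}$.

Finally, $\|Wf(H)\|\leq C$ for all $H$, and $\dist(H,L\Delta)$ is at most a constant times the largest of the numbers $0$, $-\alpha_1(H),\dots,-\alpha_r(H)$ and $2\rho(H)-L$. This proves~(iii).
\end{proof}

From now on $L$ is a large parameter. A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$. Theorem~\ref{th:transform} implies the following uncertainty principle.

\begin{corollary}\label{cor:uncertainty}
Fix $C_0>0$. Let $f,f_0\in L^2(M)$ satisfy $\|f\|=1$, $\|f_0\|\leq 1$ and
\begin{gather*}
\|f-f_0\|\leq C_0\exp(-L^{1/10}/4),\qquad \vol\{f_0\neq 0\}\leq\exp(L+C_0L^{3/5}),\\
\|\pi(\exp Y)f_0-f_0\|\leq\exp(C_0L^{3/5})\,|Y|^{1/2}\qquad\text{for all }Y\in\g{a}\cup\g{n}.
\end{gather*}
Then $E_\g{a}(f)\geq\lambda(\Delta)L^{-2}-CL^{-12/5}$. If $r\geq 2$, then also $E_\g{b}(f)\geq\lambda(\Gamma)L^{-2}-CL^{-12/5}$.
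\end{corollary}

\begin{proof}
We have $\|f_0\|_1^2\leq\vol\{f_0\neq 0\}$. By Theorem~\ref{th:transform}~(iii), if $C_1$ is large enough, $Wf_0$ has negligible $L^2$ norm outside the $C_1L^{3/5}$-neighbourhood of $L\Delta$. So does $Wf$, because $W$ is an isometry. Let $\zeta\colon\g{a}\to[0,1]$ be a $1$-Lipschitz function that equals one on this neighbourhood and is supported in the interior of a simplex
\[
\Delta'=-b\,\xi+L'\Delta,\qquad b=O(L^{3/5}),\quad L'=L+O(L^{3/5}).
\]
Put $F=\zeta\,Wf$, so that $\|F-Wf\|$ is negligible. By Theorem~\ref{th:transform}~(i), $\partial_ZWf=-W(d\pi(Z)f)$. Hence, for $\g{c}\in\{\g{a},\g{b}\}$, the gradient of $F$ in the directions of $\g{c}$ satisfies
\begin{equation}\label{eq:gradF}
\|\nabla^\g{c}F\|\leq E_\g{c}(f)^{1/2}+\text{a negligible term}.
\end{equation}
The Poincar\'e inequality holds componentwise for functions with values in a Hilbert space, so $\|\nabla^\g{a}F\|^2\geq\lambda(\Delta)(L')^{-2}\|F\|^2$. This gives the first claim.

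Let $\Gamma_0$ be the orthogonal projection of $\Gamma$ onto $\g{b}$. It is a translate of $\Gamma$ and contains $0$ in its interior. Each slice $\{y\in\g{b}:y+t\xi\in\Delta'\}$ is empty or equal to $h(t+b)\Gamma_0\subset L'\Gamma_0$. Applying the Poincar\'e inequality on each slice, we get $\|\nabla^\g{b}F\|^2\geq\lambda(\Gamma)(L')^{-2}\|F\|^2$, and the second claim follows.
\end{proof}

\section{The isoperimetric profile of a noncompact symmetric space}\label{sec:profile}

In this section we prove the main result of the article.

\begin{theorem}\label{th:profile}
Let $M=G/K$ be a symmetric space of noncompact type and rank at least two. Then, as $V\to\infty$,
\[
I(V)=hV+\frac{2\lambda(\Gamma)}{h}\,\frac{V}{(\log V)^2}+O\Bigl(\frac{V}{(\log V)^{12/5}}\Bigr).
\]
The same expansion holds for the infimum of the perimeters of the $K$-invariant sets of volume~$V$.
\end{theorem}

We will deduce the lower bound from a stronger statement. For a set $\Omega$ of finite perimeter, we denote by $\partial\Omega$ its reduced boundary and by $\nu$ the inner unit normal. Using left translations, we write $\nu=\nu_\g{a}+\sum_{\alpha\in\Sigma^+}\nu_\alpha$ with $\nu_\g{a}\in\g{a}$ and $\nu_\alpha\in\g{g}_\alpha$.

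\begin{proposition}\label{prop:lower}
Let $r\geq 2$, and let $\Omega\subset M$ have large volume $V=e^L$ and perimeter $P(\Omega)\leq 4hV$. Then
\[
\frac{1}{V}\int_{\partial\Omega}|\nu_\g{a}|\geq h+\frac{2\lambda(\Gamma)}{hL^2}-\frac{C}{L^{12/5}}.
\]
\end{proposition}

\begin{proof}
Let $\eta=L^{-1/2}$, and let $k$ be the probability density on $\g{a}$ proportional to $e^{-\eta|H|}$. Define
\[
w=\int_\g{a}k(H)\,U(\exp H)1_\Omega\,dH,\qquad f=\sqrt{w/V}.
\]
Then $\int w=V$ and $\|f\|=1$. For $Z\in\g{a}$,
\[
e^{-2\rho(Z)}w(x\exp Z)=\int_\g{a}k(H-Z)\,e^{-2\rho(H)}1_\Omega(x\exp H)\,dH.
\]
For almost every $x$, this function of $Z$ either vanishes identically or has an $\eta$-Lipschitz logarithm. Therefore $f$ lies in the domain of each $d\pi(Z)$, and the gradient of $w$ along the left-invariant distribution $\g{a}$ satisfies $|\nabla^\g{a}w|\leq(h+\eta)w$.

The operators $U(\exp H)$ commute with the vector fields in $\g{a}$ and preserve total variation. Thus $\int|\nabla^\g{a}w|\leq\int_{\partial\Omega}|\nu_\g{a}|$. Differentiating the identity $\int U(\exp t\xi)w=V$, we also get $\int\xi w=hV$, where $\xi w$ is the derivative of $w$ along $\xi$. Now
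\[
|\nabla^\g{b}w|^2=(|\nabla^\g{a}w|+\xi w)(|\nabla^\g{a}w|-\xi w)\leq 2(h+\eta)\,w\,(|\nabla^\g{a}w|-\xi w).
\]
Since $\rho$ vanishes on $\g{b}$, it follows that
\begin{equation}\label{eq:energy}
E_\g{b}(f)=\frac{1}{4V}\int_{\{w>0\}}\frac{|\nabla^\g{b}w|^2}{w}\leq\frac{h+\eta}{2}\Bigl(\frac{1}{V}\int_{\partial\Omega}|\nu_\g{a}|-h\Bigr).
\end{equation}

In view of~\eqref{eq:energy}, it only remains to find a function $f_0$ as in Corollary~\ref{cor:uncertainty}. Choose an $\exp(-L^{1/10})$-dense subset $\cal{G}$ of the ball $\{|H|\leq L^{3/5}\}$ with at most $\exp(CL^{1/10})$ elements, and let $[H]$ be a point of $\cal{G}$ nearest to $H$. Put
\begin{equation}\label{eq:f0}
w_0=\int_{|H|\leq L^{3/5}}k(H)\,U(\exp[H])1_\Omega\,dH,\qquad f_0=\sqrt{w_0/V}.
\end{equation}
Clearly $\|f_0\|\leq 1$. The function $f_0$ vanishes outside the union of the sets $\Omega\exp(-H)$, $H\in\cal{G}$, which has volume at most $\exp(L+CL^{3/5})$ by~\eqref{eq:modular}.

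Integrating along the flow of $Y\in\g{a}\cup\g{n}$, we have
\begin{equation}\label{eq:BV}
\|U(\exp Y)1_\Omega-1_\Omega\|_1\leq(P(\Omega)+hV)|Y|\leq 5hV|Y|.
\end{equation}
The mass of $k$ outside the ball is at most $C\exp(-L^{1/10}/2)$, so~\eqref{eq:BV} gives $\|w-w_0\|_1\leq CV\exp(-L^{1/10}/2)$. Moreover, $\exp Y\exp H=\exp H\exp Y'$, where $Y'=\Ad(\exp(-H))Y$ satisfies $|Y'|\leq e^{C|H|}|Y|$. Hence~\eqref{eq:BV} also gives
\[
\|U(\exp Y)w_0-w_0\|_1\leq\exp(CL^{3/5})\,V|Y|.
\]
For nonnegative functions we have $\|\sqrt{u}-\sqrt{u'}\|^2\leq\|u-u'\|_1$ and $\pi(s)\sqrt{u}=\sqrt{U(s)u}$. Thus all the assumptions of Corollary~\ref{cor:uncertainty} hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:profile}]
The lower bound is trivial for sets with $P(\Omega)>4hV$, and follows from Proposition~\ref{prop:lower} for the others, as $|\nu_\g{a}|\leq 1$.

For the upper bound we use polar coordinates. Let $D$ be relatively compact in the interior of $\g{a}^+$. The volume and the perimeter of $K\exp(D)\cdot o$ are the integrals over $D$ and $\partial D$ of a fixed multiple of $\prod_{\alpha\in\Sigma^+}(\sinh\alpha)^{\dim\g{g}_\alpha}$. For large $\ell$, let $\psi\geq 0$ be the first Dirichlet eigenfunction of $\ell\Gamma$ with $\max\psi=1$, and take
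\[
D=\bigl\{y+t\xi:\ y\in\ell\Gamma,\ \ e^{h\sqrt\ell}<e^{ht}<e^{2h\sqrt\ell}\psi(y)^2\bigr\}.
\]
All positive roots are at least $c\sqrt\ell$ on $D$. So the density is a constant multiple of $e^{\ell+ht}$ there, up to a relative error $O(e^{-c\sqrt\ell})$. Up to such errors and a common factor $Ce^{\ell+2h\sqrt\ell}$, the volume is $h^{-1}\int\psi^2$, and the bottom face $t=\sqrt\ell$ can be ignored. The rest of $\partial D$ lies in the graph of $2\sqrt\ell+(2/h)\log\psi$, and its contribution to the perimeter is at most
\[
\int\psi^2\Bigl(1+\frac{4|\nabla\psi|^2}{h^2\psi^2}\Bigr)^{1/2}\leq\int\Bigl(\psi^2+\frac{2}{h^2}|\nabla\psi|^2\Bigr)=\Bigl(1+\frac{2\lambda(\Gamma)}{h^2\ell^2}\Bigr)\int\psi^2.
\]
The ratio of perimeter to volume is therefore at most $h+2\lambda(\Gamma)/(h\ell^2)+O(e^{-c\sqrt\ell})$. The volume $V$ depends continuously on $\ell$ and satisfies $\log V=\ell+O(\sqrt\ell)$. Hence it takes every large value, and the upper bound follows.
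\end{proof}

\section{Applications to isoperimetric regions, CMC hypersurfaces and eigenvalues}\label{sec:applications}

\subsection{The shape of large isoperimetric regions}
For $x,y\in M$, let $\vec d(x,y)\in\g{a}^+$ be the vector-valued distance, that is, the $G$-invariant function with $\vec d(o,\exp(H)\cdot o)=H$ for all $H\in\g{a}^+$. It is $1$-Lipschitz in each variable. Interchanging $x$ and $y$ changes it by the opposition involution, which is a linear isometry preserving $\Gamma$; see~\cite{KL}. We call $\{y:\vec d(x,y)\in L\Gamma\}$ the \emph{polyhedral sphere} of centre $x$ and size $L$. It encloses a volume $e^{L+o(L)}$.

The next result says that an almost optimal set lies mostly near a few polyhedral spheres, and that it extends along the whole of such a sphere. In particular, it applies to isoperimetric regions. By contrast, the vector-valued distance from the centre of a large geodesic ball to most of its points lies near the single direction $\xi$.

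\begin{theorem}\label{th:shape}
Let $r\geq 2$, and consider a sequence of sets $\Omega\subset M$ with volumes $V=e^L\to\infty$ and perimeters $I(V)+o(V/L^2)$. Fix $\varepsilon>0$. Then all but finitely many of these sets have the following properties.
\begin{enumerate}[{\rm (i)}]
\item Except for a subset of volume at most $\varepsilon V$, the set $\Omega$ is covered by at most $V^\varepsilon$ shells of the form $\{y:\dist(\vec d(x,y),L\Gamma)\leq\varepsilon L\}$, with $x\in M$.
\item There is a point $x\in M$ such that, for every $H\in L\Gamma$,
\[
\vol\{y\in\Omega:|\vec d(x,y)-H|\leq\varepsilon L\}\geq V^{1-\varepsilon}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By the remark on the opposition involution, we may work with $\vec d(y,x)$ instead of $\vec d(x,y)$. We keep the notation of the proofs of Corollary~\ref{cor:uncertainty} and Proposition~\ref{prop:lower}. By Theorem~\ref{th:profile}, \eqref{eq:energy} and~\eqref{eq:gradF}, we have $\|\nabla^\g{b}F\|^2\leq(\lambda(\Gamma)+o(1))(L')^{-2}$. Let $\psi\geq 0$ be the first Dirichlet eigenfunction of $L'\Gamma_0$ with unit $L^2$ norm, extended by zero. Since the first eigenvalue is simple, there is a function $v\colon\R\to L^2(M)$ such that $F(y+t\xi)-\psi(y)v(t)$ tends to zero in $L^2$.

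Fix $0<\beta<1$. If $h(t+b)\leq\beta L'$, then $F(\cdot+t\xi)$ vanishes outside $\beta L'\Gamma_0$, where $\psi^2$ has a fixed positive mass. So these values of $t$ contribute $o(1)$ to $\int\|v\|^2$, and so do those with $h(t+b)>L'$. Letting $\beta$ tend slowly to $1$, we may assume that $v$ is supported in an interval $J$ on which $ht=L+o(L)$. Then
\begin{equation}\label{eq:product}
\iint\|Wf_0(y+t\xi)-\psi(y)v(t)\|^2\,dy\,dt\to 0,\qquad\int_J\|v(t)\|^2\,dt\to 1.
\end{equation}
The set $\cal{R}=L'\Gamma_0+J\xi$ lies within distance $o(L)$ of $L\Gamma$.

Put $\tau=\exp(-L^{4/5})$. By Theorem~\ref{th:transform}~(ii) and the continuity estimate for $f_0$,
\begin{equation}\label{eq:regular}
\|(\pi(\exp Y)-1)Wf_0(H)\|\text{ is negligible, uniformly for }H\in\g{a},\ Y\in\g{a}\cup\g{n},\ |Y|\leq\tau.
\end{equation}
For measurable subsets $\Omega'\subset\Omega$, let $f_0'$ be defined by~\eqref{eq:f0} with $1_{\Omega'}$ in place of $1_\Omega$ and the same $V$. Thus $0\leq f_0'\leq f_0$.

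\emph{Claim.} Let $H_1,\dots,H_l\in\cal{R}$, with $l$ fixed, and $g=\min_i|Wf_0'(H_i)|$. If $\|\cal{A}_\tau g\|\geq L^{-C}$, then there is $x\in M$ such that, for each $i$ and each fixed $\delta>0$,
\[
\vol\{y\in\Omega':|\vec d(y,x)-H_i|\leq 2\delta L\}\geq V^{1-o(1)}.
\]

To see this, let $u_i=\pi(\exp(-H_i))f_0'$. Since $2\rho(H_i)=L+o(L)$, both $\|u_i\|_1$ and $\|u_i\|_\infty$ are at most $e^{o(L)}$. Hence $\|g\|_1\leq\|Tu_1\|_1\leq e^{o(L)}$, and by~\eqref{eq:average} there is $x$ with $\int_{B(x,2)}g\geq e^{-o(L)}$. The integrability condition on $\mu$ gives
\[
\int_{B(x,2)}g\leq\int_{B(x,2)}|\pi(\mu)u_i|\leq C\int_{B(x,2+\delta L)}u_i+Ce^{-\delta L}\|u_i\|_1.
\]
So $u_i$ is nonzero on a subset of $B(x,2+\delta L)$ of volume at least $e^{-o(L)}$. For each $z$ in this subset there is $H'\in\cal{G}$ with $y=z\exp(H'-H_i)\in\Omega'$. As $\cal{G}$ has $e^{o(L)}$ elements, a single $H'$ serves for a set of points $z$ of volume at least $e^{-o(L)}$. By~\eqref{eq:modular}, the corresponding points $y$ fill a volume at least $V^{1-o(1)}$. The vector $H_i$ lies within $o(L)$ of $\g{a}^+$, so these points satisfy $\vec d(y,z)=H_i+o(L)$. Since $d(z,x)\leq 2+\delta L$, the claim follows.

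We prove (i). Let $\Omega'\subset\Omega$ be arbitrary subsets of volume at least $\varepsilon V$. Then $\langle f_0,f_0'\rangle\geq\|f_0'\|^2\geq\varepsilon/2$. The map $W$ is an isometry and, by~\eqref{eq:product}, $Wf_0$ has norm $o(1)$ outside $\cal{R}$. So there is $H_1\in\cal{R}$ with $\langle Wf_0(H_1),Wf_0'(H_1)\rangle\geq cL^{-r}$. By~\eqref{eq:regular}, applying $\cal{A}_\tau^*$ to the first factor has a negligible effect. Thus $\|\cal{A}_\tau Wf_0'(H_1)\|\geq cL^{-r}$, and the claim applies with $l=1$ because $\cal{A}_\tau$ preserves positivity. Consequently, for large $L$, every such $\Omega'$ meets some shell in a set of volume at least $V^{1-\varepsilon}$. Removing shells from $\Omega$ one at a time, we obtain~(i).

Finally we prove (ii). Choose small open balls $B_1,\dots,B_l$, relatively compact in the interior of $\Gamma_0$, such that any choice of one point in each of them is $\varepsilon/2$-dense in $\Gamma_0$. The interval $J$ has length $o(L)$. Hence, by~\eqref{eq:product}, there is $t\in J$ with $\|v(t)\|^2\geq 1/L$ and
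\[
\int\|Wf_0(y+t\xi)-\psi(y)v(t)\|^2\,dy=o(\|v(t)\|^2).
\]
On $L'B_i$ the function $\psi^2$ has a fixed positive mass and is at least $cL^{1-r}$. So there are $y_i\in L'B_i$ such that, with $H_i=y_i+t\xi$,
\[
\|\psi(y_i)^{-1}Wf_0(H_i)-v(t)\|=o(\|v(t)\|).
\]
It follows that $g=\min_i|Wf_0(H_i)|$ has norm at least $cL^{-r/2}$. The operators $\pi(s)$ commute with minima and absolute values, so~\eqref{eq:regular} shows that $\|\cal{A}_\tau g-g\|$ is negligible. The claim, with $\Omega'=\Omega$ and $\delta=\varepsilon/8$, now gives~(ii).
\end{proof}

\subsection{Closed CMC hypersurfaces}
We say that a bounded set of finite perimeter is a \emph{soap bubble} with mean curvature $\cal{H}\in\R$ if, along the flow of every smooth vector field, the first variation of its perimeter is $\cal{H}$ times that of its volume. Isoperimetric regions are soap bubbles. So are the domains bounded by closed connected embedded CMC hypersurfaces, with $\cal{H}$ the sum of the principal curvatures with respect to the inner normal. The first part of the next theorem needs no minimizing or stability assumption.

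\begin{theorem}\label{th:cmc}
Let $r\geq 2$, and let $\Omega\subset M$ be a soap bubble with mean curvature $\cal{H}$ and large volume $V=e^L$.
\begin{enumerate}[{\rm (i)}]
\item If no de Rham factor of $M$ is a hyperbolic plane $\R H^2$, then
\[
\cal{H}\geq h+\frac{2\lambda(\Gamma)}{hL^2}-\frac{C}{L^{12/5}}.
\]
\item If $\Omega$ is an isoperimetric region, then $\cal{H}=h+2\lambda(\Gamma)/(hL^2)+O(L^{-12/5})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Omega_t=\Omega\exp(-t\xi)$. In a left-invariant frame, the differential of right translation by $\exp(-t\xi)$ is $\Ad(\exp t\xi)$. Hence
\begin{equation}\label{eq:flow}
\vol(\Omega_t)=e^{ht}V,\qquad P(\Omega_t)=e^{ht}\int_{\partial\Omega}\Bigl(|\nu_\g{a}|^2+\sum_{\alpha\in\Sigma^+}e^{-2t\alpha(\xi)}|\nu_\alpha|^2\Bigr)^{1/2}.
\end{equation}
Put $a=\sum_\alpha\alpha(\xi)|\nu_\alpha|^2\geq 0$. Differentiating at $t=0$, we get the Minkowski type formula
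\begin{equation}\label{eq:minkowski}
\cal{H}V=\int_{\partial\Omega}\Bigl(1-\frac{a}{h}\Bigr).
\end{equation}

Under the assumption in (i), we have $2\alpha(\xi)\leq h=\sum_{\beta\in\Sigma^+}(\dim\g{g}_\beta)\beta(\xi)$ for every $\alpha\in\Sigma^+$. Indeed, it suffices to check this for the highest root $\alpha$ of each irreducible factor. As the factor is not $\R H^2$, either $\dim\g{g}_\alpha\geq 2$, or $\alpha$ is the sum of two distinct positive roots, or $\alpha=2\beta$ with $\dim\g{g}_\beta\geq 2$. The inequality is clear in each case. Therefore
\[
1-\frac{a}{h}\geq\frac{1+|\nu_\g{a}|^2}{2}\geq\max\Bigl\{\frac12,|\nu_\g{a}|\Bigr\}.
\]
We may assume $\cal{H}\leq 2h$. Then~\eqref{eq:minkowski} gives $P(\Omega)\leq 4hV$ and $\cal{H}V\geq\int_{\partial\Omega}|\nu_\g{a}|$, and (i) follows from Proposition~\ref{prop:lower}.

If $\Omega$ is an isoperimetric region, \eqref{eq:flow} with $t=1$ yields
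\[
\frac{I(e^hV)}{e^hV}\leq\frac{I(V)}{V}-\frac{c}{V}\int_{\partial\Omega}a.
\]
By Theorem~\ref{th:profile}, $\int_{\partial\Omega}a=O(VL^{-12/5})$. Now (ii) follows from~\eqref{eq:minkowski} and Theorem~\ref{th:profile}.
\end{proof}

\subsection{The Faber--Krahn inequality}
Let $\Lambda(V)$ be the infimum of the first Dirichlet eigenvalues of the open subsets of $M$ with volume $V$. Here the relevant simplex is $\Delta$ itself.

\begin{theorem}\label{th:FK}
For every symmetric space of noncompact type we have, as $V\to\infty$,
\[
\Lambda(V)=|\rho|^2+\frac{\lambda(\Delta)}{(\log V)^2}+O\Bigl(\frac{1}{(\log V)^{12/5}}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $f$ be smooth and compactly supported in an open set of volume $V=e^L$, with $\|f\|=1$. For $Z\in\g{a}$ we have $Zf=d\pi(Z)f+\rho(Z)f$, and $d\pi(Z)$ is skew-adjoint. Thus $\|\nabla f\|^2\geq|\rho|^2+E_\g{a}(f)$. For the lower bound we may assume $\|\nabla f\|\leq h$. Then $\|\pi(\exp Y)f-f\|\leq\min\{2,C|Y|\}$ for $Y\in\g{a}\cup\g{n}$, and Corollary~\ref{cor:uncertainty} applies with $f_0=f$.

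For the upper bound, let $\psi$ be the first Dirichlet eigenfunction of $D=\sqrt\ell\,\xi+\ell\Delta$. Consider the $K$-invariant function on $K\exp(D)\cdot o$ given by $e^{-\rho}\psi$ in polar coordinates. As in the proof of Theorem~\ref{th:profile}, the density on $D$ is a multiple of $e^{2\rho}$ up to a relative error $O(e^{-c\sqrt\ell})$. Hence the Rayleigh quotient of this function is $|\rho|^2+\lambda(\Delta)\ell^{-2}+O(e^{-c\sqrt\ell})$. The volume $V$ of its support depends continuously on $\ell$ and satisfies $\log V=\ell+O(\sqrt\ell)$, which concludes the proof.
\end{proof}

\end{document}
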